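\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[unicode]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}
\def\cM{\mathcal{M}}
\def\GL{\mathrm{GL}}
\def\ga{\gamma}
\def\si{\sigma}
\def\ep{\varepsilon}
\DeclareMathOperator{\re}{Re}

\title{Creative telescoping for matrix-valued double sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that decides whether a matrix-valued hypergeometric term in two variables, of any size, is a sum of two partial differences. For a double sum it finds all telescopers of a prescribed order, with scalar or matrix coefficients, or proves that there are none. The key is an effective finiteness theorem: up to shifts, a compatible system of difference equations in the plane acquires new rational solutions on only finitely many rational lines.
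\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Few parts of classical analysis have been handed over to the computer as completely as hypergeometric summation. In 1978 Gosper \cite{Go} showed how to decide whether a hypergeometric term is the difference of another one, and the creative telescoping of Zeilberger and Wilf \cite{Ze,WZ} turned this into a method for proving identities. The power to \emph{decide}, however, has largely stayed with single sums. For multiple sums there are good procedures that look for a certificate \cite{CHM,Ch,Ko,PS}, but a failure to find one proves nothing, because the poles of a certificate are not known in advance. Andrews and Paule \cite{AP} asked for an algorithmic reduction of multiple sums, and a multivariate Gosper algorithm is Problem~9 in the list of Chen and Kauers \cite{CK}. The problem has been solved for rational summands, first in two variables \cite{CS,HW} and then in general \cite{CDF,CDFW}.

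Matrix-valued special functions call for more. Koelink, Rom\'an and Zudilin \cite{KRZ} expanded the matrix-valued Gegenbauer polynomials in scalar ones by a telescoping argument with matrix coefficients. They had to set it up by hand, and they asked for algorithms in this non-commutative setting. The natural summands there have the form $fH$, where $f$ is a matrix of rational functions and $H$ is an invertible $r\times r$ matrix satisfying
\[
H(x+1,y)=A_1(x,y)\,H(x,y),\qquad H(x,y+1)=A_2(x,y)\,H(x,y)
\]
with rational matrices $A_1$ and $A_2$. For single sums of such terms the necessary tools exist: see Abramov and Barkatou \cite{AB}, Chyzak \cite{Ch} and Du \cite{Du}. For double sums we know of no decision procedure in the literature, even when $r=1$.

In this paper we give one for every $r$. Theorem~\ref{thm:main} computes all constant linear combinations of given terms that can be written as $\Delta_x(gH)+\Delta_y(hH)$ with rational $g$ and $h$. Nothing is assumed about the system or about the denominators. The case $r=1$ answers the problem of Chen and Kauers in two variables. In general we obtain telescopers of provably minimal order for matrix-valued double sums (Corollary~\ref{cor:tel}).

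The obstacle is that a certificate may need a pole along a line that is not a singularity of the data; an example closes Section~\ref{sec:terms}. Such a pole occurs when the system, restricted to the line, gains a rational solution. For $r=1$ the term is a product of gamma functions, and one can look for cancellations among them. For $r>1$ there is no such description, and closed forms along isolated lines are a delicate matter already for the Gauss function \cite{IK}. Our main structural result, Theorem~\ref{thm:lines}, says that these lines form finitely many classes under shifts, and it confines them to a computable list. In Section~\ref{sec:infinity} we bound the growth of a solution uniformly in the line. In Section~\ref{sec:lines} we show that, if the direction of the line is a long vector, the solution keeps a bounded degree through many successive shifts. A descending chain argument then shows that it does so forever, which forces a solution on the generic parallel line. The algorithm is assembled in Section~\ref{sec:algorithm}, and Section~\ref{sec:discussion} states what is left open.

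Several ingredients are adapted from earlier work. The normalisation of singularities in Lemma~\ref{lem:normal} is due to Sabbah \cite{Sa}; see also \cite[Thm.~6.2]{Du}. Section~\ref{sec:infinity} follows the classical formal reduction of difference systems \cite{Pr,PuS}, with the slope of the line as a parameter. Our pole estimates are uniform versions of Abramov's universal denominator \cite{Ab}, and the sorting of poles by their stabilisers comes from Chen and Singer \cite{CS}. We prove these ingredients in the form in which we need them.

\section{Matrix-valued hypergeometric terms}\label{sec:terms}

We first fix the setting and recall two facts about a single recurrence. Then we put the singularities of a term into a convenient position.

Let $K$ be the algebraic closure of an explicitly given finitely generated extension of $\Q$, so that $K$ may contain parameters. One can factor polynomials over $K$ and find the $\Q$-linear relations among given elements of $K$. Put $s=(x,y)$ and $F=K(x,y)$. For $\ga\in\Z^2$ let $\si^\ga$ be the shift $s\mapsto s+\ga$, and let $\si_1,\si_2$ correspond to the unit vectors $e_1,e_2$. A \emph{system} of rank $r$ is a pair $A_1,A_2\in\GL_r(F)$ such that
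\begin{equation}\label{eq:compat}
\si_2(A_1)A_2=\si_1(A_2)A_1 .
\end{equation}
It determines matrices $A_\ga$ with $A_{e_i}=A_i$ and $A_{\ga+\delta}=\si^\delta(A_\ga)A_\delta$. On the space $M=F^r$ of row vectors we have commuting operators
\[
S^\ga m=\si^\ga(m)A_\ga,\qquad S_i=S^{e_i},
\]
which describe the shifts of the term $mH$. We call $f\in M$ \emph{summable} if
\[
f=(S_1-1)g+(S_2-1)h\quad\text{for some } g,h\in M .
\]
A change of basis $G$ replaces $A_\ga$ by $\si^\ga(G)A_\ga G^{-1}$ and $m$ by $mG^{-1}$, and does not affect summability.

Systems are closed under direct sums and Kronecker products, so two-sided expressions $H_1fH_2$ are covered. So are products of hypergeometric terms, harmonic numbers and classical orthogonal polynomials with integer-linear indices. By the expansion in \cite[\S3]{KRZ}, this includes the entries of the matrix-valued Gegenbauer polynomials $P_n^{(\nu)}$ as functions of $n$ and $\nu$.

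The first fact we need is the algorithm of Abramov and Barkatou \cite{AB}. For $k=K$ or $k=K(x)$ and $B\in\GL_r(k(y))$, it computes a $k$-basis of the solutions $m\in k(y)^r$ of $m(y+1)B(y)=m(y)$. By adjoining constant unknowns, it also finds all $h\in k(y)^r$ and $c_i\in k$ with
\begin{equation}\label{eq:single}
h(y+1)B(y)-h(y)=c_1m_1+\dots+c_Nm_N
\end{equation}
for given $m_1,\dots,m_N$.

The second fact is the existence of \emph{cyclic vectors}, that is, of $m$ such that $m,S_2m,\dots,S_2^{r-1}m$ is a basis. Indeed, for $m=\sum_{k<r}y^km_k$ with constant vectors $m_k$, the determinant of these $r$ vectors is a polynomial in the entries of the $m_k$. It is non-zero because the matrix $((y+j)^k)_{j,k<r}$ is invertible, so some integer vectors $m_k$ will do. The same holds for $S_1$, and over any extension of $F$ to which the shifts extend.

\medskip
A \emph{curve} $Z$ is an irreducible curve in the affine plane over $K$, and $O_Z\subset F$ is the ring of functions without a pole along $Z$. A \emph{rational line} is a line $l=c$, where $l$ is a primitive integer linear form and $c\in K$. Its \emph{direction} is the primitive vector $w\in\Z^2$ with $l(w)=0$, taken up to sign. The stabiliser of such a line in $\Z^2$ is $\Z w$, and every other curve has trivial stabiliser. By an \emph{orbit} we mean an orbit of curves under $\Z^2$.

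\begin{lemma}\label{lem:normal}
One can compute a change of basis after which all poles of $A_1^{\pm1}$ and $A_2^{\pm1}$ lie on rational lines.
\end{lemma}

\begin{proof}
Let $Z$ have trivial stabiliser, and consider the $O_Z$-lattices $S^\ga O^r_{Z+\ga}$ in $M$. Those attached to $\ga$ and $\ga+e_i$ coincide unless $Z+\ga$ is a pole of $A_i^{\pm1}$, which happens for finitely many $\ga$. After finitely many edges are removed from the grid $\Z^2$, one component still contains all but finitely many vertices. Hence all but finitely many of these lattices equal a single lattice $L_Z$. By construction $S^\ga L_{Z+\ga}=L_Z$, and $L_Z=O_Z^r$ for all but finitely many $Z$. The curves in question correspond to primes of the principal ideal domain $K(x)[y]$, so some basis of $M$ is a basis of every $L_Z$. This basis has the required property. The property can be tested, so such a basis can be found by enumeration.
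\end{proof}

From now on the system is normalised in this way. The poles of all $A_\ga$ then lie in finitely many distinct \emph{singular orbits}
\[
\{l_j=c_j+n:\ n\in\Z\},\qquad j=1,\dots,J .
\]
We may assume $J\ge1$. The directions of these lines are the \emph{singular directions}.

\begin{lemma}\label{lem:denom}
One can compute an integer $C\geq1$ such that, for every $\ga\in\Z^2$, the matrix $d_\ga A_\ga$ is polynomial, where
\[
d_\ga=\prod_{j=1}^J\prod_n(l_j-c_j-n)^C
\]
and $n$ runs over the integers for which the segment from $n$ to $n+l_j(\ga)$ meets $[-C,C]$.
\end{lemma}

\begin{proof}
Fix $j$ and a basis $u,u'$ of $\Z^2$ with $l_j(u)=0$ and $l_j(u')=1$. Let $C_0$ bound both $|n|$ and the order of the poles $l_j=c_j+n$ of $A_{\pm u}$ and $A_{\pm u'}$. A path from $0$ to $\ga$ with steps $\pm u,\pm u'$ writes $A_\ga$ as a product of shifts of these matrices. The factor at the vertex $\delta$ has a pole along $l_j=c_j+n$ only if the level $n+l_j(\delta)$ lies in $[-C_0,C_0]$.

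If the segment from $n$ to $n+l_j(\ga)$ misses this interval, a path with monotone level shows that there is no pole. In any case we can move along $\pm u'$ to the level $C_0+1$, then along $\pm u$, and then along $\pm u'$ again. This path has at most $2(2C_0+1)$ singular factors, which bounds the order of the pole.
\end{proof}

To speak about the position of a line we use a $\Q$-linear map $\re\colon K\to\Q$ with $\re1=1$. In computations it is evaluated at finitely many numbers only, where its values can be chosen by linear algebra.

\begin{remark}\label{rem:example}
Take $H=\Gamma(x)/\Gamma(y)$, so that $A_1=x$ and $A_2=1/y$. Then
\[
\frac1y=(S_1S_2-1)\frac1{x-y}=(S_1-1)\,S_2\frac1{x-y}+(S_2-1)\frac1{x-y}
\]
is summable. There is no certificate with poles on horizontal and vertical lines only. Indeed, $K(x)\otimes K(y)$ modulo differences is the tensor product of the two univariate quotients, and neither $\Gamma(x)$ nor $1/\Gamma(y+1)$ is summable in Gosper's sense. The extra pole reflects the fact that $H$ is rational on the line $x=y$.
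\end{remark}

\section{The structure of a term at infinity}\label{sec:infinity}

Let $Z$ be a rational line whose direction $w$ is not singular. A \emph{solution on $Z$} is a row vector $\eta$ of rational functions on $Z$ with $\eta(s+w)A_w(s)=\eta(s)$. The goal of this section is a bound for the growth of $\eta$ that does not depend on $Z$.

Put $z=1/x$ and $t=y/x$. We work over rings $R=\cO((\zeta))$, where $\zeta=z^{1/p}$ and $\cO$ is the ring of regular functions on an irreducible affine curve that is \'etale over the $t$-line. \emph{Enlarging} $R$ means replacing $p$ by a multiple and adjoining finitely many algebraic functions of $t$ to $\cO$, inverting whatever is necessary. We start with an $R$ that contains the entries of all $A_\ga$.

Let $v$ be the valuation with $v(z)=1$. A matrix $B$ is \emph{integral} if $v(B)\ge0$, and then $\bar B$ denotes its reduction modulo $\zeta$. A \emph{lattice} is a lattice over $\operatorname{Frac}(\cO)[[\zeta]]$. After enlarging $R$, any lattice has a basis with entries in $\cO[\zeta^{\pm1}]$ whose matrix is invertible over $R$. The shifts act on $R$ by Taylor expansion. For $a\in\cO$ and $a'=da/dt$,
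\begin{equation}\label{eq:shift}
\begin{aligned}
(\si_1-1)(az^\rho)&=-(\rho a+ta')z^{\rho+1}+O(z^{\rho+2}),\\
(\si_2-1)(az^\rho)&=a'z^{\rho+1}+O(z^{\rho+2}).
\end{aligned}
\end{equation}
In particular, $\si_i-1$ raises the valuation by at least $1$. The next two lemmas apply to any system over $R$, with $i\in\{1,2\}$ and $\ep\in\{0,1\}$.

\begin{lemma}\label{lem:split}
Let $A_i=\ep+z^\rho B$ with $B$ integral, and assume $\rho<1$ if $\ep=1$. If $\bar B$ has two distinct eigenvalues then, after enlarging $R$, the system is a direct sum of two systems of smaller rank.
\end{lemma}

\begin{proof}
After a change of basis in $\GL_r(\cO)$ we may assume that $\bar B$ has two diagonal blocks, and that the resultant of their characteristic polynomials is a unit. By \eqref{eq:shift}, the change of basis $1+\zeta^kY$ with $k\geq1$ alters $B$ by $\zeta^k(Y\bar B-\bar BY)$ modulo $\zeta^{k+1}$. The map $Y\mapsto Y\bar B-\bar BY$ is invertible on off-diagonal blocks. Successive approximation therefore makes $B=\operatorname{diag}(B',B'')$.

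Let $Y$ be the upper right block of the other matrix $A_{i'}$. By \eqref{eq:compat},
\[
\si_{i'}(\ep+z^\rho B')\,Y=\si_i(Y)\,(\ep+z^\rho B'').
\]
If $Y\ne0$, its leading coefficient $Y_0$ satisfies $\bar B'Y_0=Y_0\bar B''$, which is impossible. The lower left block vanishes for the same reason.
\end{proof}

\begin{lemma}\label{lem:companion}
After enlarging $R$ there is a basis in which $A_i=\ep+z^\rho B$ with $B$ integral, where $\rho\le1$ if $\ep=1$, and $\bar B$ is not nilpotent unless $\ep=\rho=1$.
\end{lemma}

\begin{proof}
Put $\phi=S_i-\ep$ and take a cyclic vector $m$, with $\phi^rm=\sum_{j<r}\alpha_j\phi^jm$. Let $\rho=\min_jv(\alpha_j)/(r-j)$, replaced by $1$ if $\ep=1$ and this minimum exceeds $1$. By \eqref{eq:shift}, the basis $z^{-j\rho}\phi^jm$, $0\le j<r$, gives the stated shape. Unless $\ep=\rho=1$, the matrix $\bar B$ is a companion matrix with a non-zero coefficient.
\end{proof}

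Suppose that $A_i=\ep+z^\rho B$ with $B$ integral, and that $\ep=0$ or $\rho<1$. Then $\bar B$ is nilpotent if and only if
\begin{equation}\label{eq:nilp}
z^{-n\rho}(S_i-\ep)^nm\to0\quad\text{as } n\to\infty, \text{ for every } m .
\end{equation}
This condition does not depend on the basis.

We also need some systems of rank one. Let $X_1,X_2$ be units of $\cO$ with
\begin{equation}\label{eq:lagr}
X_1'/X_1+tX_2'/X_2=0 .
\end{equation}
Write $X^\ga=X_1^{\ga_1}X_2^{\ga_2}$ and $\partial_\ga=\ga_1\partial_x+\ga_2\partial_y$. The formal expression $\Phi=x\log X_1+y\log X_2$ satisfies
\[
\partial_\ga\Phi=\log X^\ga,\qquad \partial_\ga^2\Phi=z\,(\ga_2-\ga_1t)^2\,X_2'/X_2 .
\]
Hence the expansions of $\exp(\Phi(s+\ga)-\Phi(s))$, namely
\begin{equation}\label{eq:twist}
a_\ga=X^\ga\exp\bigg(\sum_{k\ge2}\frac{\partial_\ga^k\Phi}{k!}\bigg)\in\cO[[z]],
\end{equation}
form a system of rank one. Here $v(\partial_\ga^k\Phi)\ge k-1$. We put $a_i=a_{e_i}$.

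\begin{prop}\label{prop:formal}
Over a suitable $R$, the system is a direct sum of blocks of the following types, with $B_1,B_2$ integral and $a_i$ as in \eqref{eq:twist}.
\begin{enumerate}
\item[(a)] $A_i=z^{\rho_i}B_i$, where $(\rho_1,\rho_2)\ne(0,0)$ and $\bar B_1,\bar B_2$ are invertible over $\cO$.
\item[(b)] $A_i=a_i(1+z^\rho B_i)$, where $0<\rho<1$ and $\bar B_1+t\bar B_2$ is invertible over $\cO$.
\item[(c)] $A_i=a_i(1+zB_i)$, where the eigenvalues of $\bar B_1+t\bar B_2$ are constant.
\end{enumerate}
The ring $R$ can be computed, and so can the change of basis to any order.
\end{prop}

\begin{proof}
We use induction on the rank. Whenever Lemma~\ref{lem:split} applies we are done, so we may assume that each reduction met below has a single eigenvalue.

Lemma~\ref{lem:companion} with $\ep=0$ gives lattices $\Lambda_i$ with $S_i\Lambda_i=z^{\rho_i}\Lambda_i$. The sum $\Lambda=\sum_{j\in\Z}z^{-j\rho_2}S_2^j\Lambda_1$ lies in a multiple of $\Lambda_2$, so it is a lattice. It satisfies $S_i\Lambda=z^{\rho_i}\Lambda$ for both $i$. If $(\rho_1,\rho_2)\neq(0,0)$, we have type~(a).

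Otherwise let $X_i$ be the eigenvalue of $\bar A_i$ in a basis of $\Lambda$. From \eqref{eq:compat} we get
\begin{equation}\label{eq:det}
\frac{\si_2(\det A_1)}{\det A_1}=\frac{\si_1(\det A_2)}{\det A_2},
\end{equation}
and the coefficient of $z$ in this identity gives \eqref{eq:lagr}. Divide $A_i$ by $a_i$. Then $\bar A_i$ is unipotent, so $(S_i-1)^nm\to0$ for all $m$.

Lemma~\ref{lem:companion} with $\ep=1$ now gives new lattices $\Lambda_i$ and exponents $\rho_i\le1$ with $(S_i-1)\Lambda_i\subset z^{\rho_i}\Lambda_i$. By \eqref{eq:nilp} we have $\rho_i>0$. Let $\rho=\min(\rho_1,\rho_2)$, and let $m$ run through a basis. The vectors
\[
z^{-(j+k)\rho}(S_2-1)^k(S_1-1)^jm,\qquad j,k\ge0,
\]
lie in a fixed multiple of $\Lambda_2$, so they generate a lattice. In a basis of it, $A_i=1+z^\rho B_i$ with both $B_i$ integral. We rewrite \eqref{eq:compat} as
\begin{equation}\label{eq:comm}
(\si_2A_1-A_1)A_2-(\si_1A_2-A_2)A_1+z^{2\rho}[B_1,B_2]=0 .
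\end{equation}

If $\rho<1$, then \eqref{eq:comm} gives $[\bar B_1,\bar B_2]=0$. By \eqref{eq:nilp}, the eigenvalues $b_1,b_2$ of $\bar B_1,\bar B_2$ are not both zero. The coefficient of $z^{1+\rho}$ in \eqref{eq:det} gives $b_1'+\rho b_2+tb_2'=0$, that is,
\[
(b_1+tb_2)'=(1-\rho)b_2 .
\]
Hence $b_1+tb_2\ne0$, and we have type~(b).

If $\rho=1$, the coefficient of $z^2$ in \eqref{eq:comm} shows that $T=\bar B_1+t\bar B_2$ satisfies $T'=[\bar B_2,T]$. The traces of the powers of $T$ are therefore constant, and we have type~(c).

Each shape used above is a condition on finitely many coefficients, and it is reached by a change of basis with entries in some $\cO[\zeta^{\pm1}]$. Such a change of basis can be found by enumeration. The series in Lemma~\ref{lem:split} are computed term by term. Thus the construction is effective.
\end{proof}

\begin{prop}\label{prop:growth}
One can compute an integer $D_\infty\geq0$ and a finite set of directions, containing the vertical and the singular ones, such that every solution on a line of any other direction has degree at most $D_\infty$ at $x=\infty$.
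\end{prop}

\begin{proof}
Exclude also the directions $w=(w_1,w_2)$ for which $t_0=w_2/w_1$ is not the image of a point of $\operatorname{Spec}\cO$, and those with $\rho_1w_1+\rho_2w_2=0$ for a block of type~(a). For any other $w$, fix a point above $t_0$. On the line $y=t_0x+c$ we have $t=t_0+cz$. Expansion at the chosen point gives a homomorphism $R\to K((\zeta))$ that commutes with $\si^w$ and does not decrease valuations. It is therefore enough to bound the exponent $\kappa$ of a solution $\eta=z^\kappa(\eta_0+\cdots)$, $\eta_0\ne0$, of a single block.

In type~(a), $A_w$ is $z^{\rho_1w_1+\rho_2w_2}$ times an invertible integral matrix, so there is no such solution.

For the other types, note that $w_2-w_1t=O(z)$ on the line, and that $(\log X^w)'=(w_2-w_1t)X_2'/X_2$ vanishes at $t_0$. So \eqref{eq:twist} restricts to $a_w=X^w(t_0)(1+O(z^2))$. With $T=\bar B_1+t\bar B_2$, and with $\rho=1$ in type~(c), we get on the line
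\[
A_w=X^w(t_0)\bigl(1+w_1z^\rho\,T(t_0)+O(z^\rho\zeta)\bigr).
\]
We also have $\si^w\eta-\eta=-\kappa w_1z^{\kappa+1}\eta_0+O(z^{\kappa+1}\zeta)$. The equation $\si^w(\eta)A_w=\eta$ first forces $X^w(t_0)=1$. In type~(b) it then gives $\eta_0T(t_0)=0$, which is impossible. In type~(c) it gives $\eta_0T(t_0)=\kappa\eta_0$, so $\kappa$ is one of finitely many constants.
\end{proof}

\section{Rational solutions along lines}\label{sec:lines}

For a direction $w$ with linear form $l$, put
\[
M^w=\{m\in M: S^wm=m\}.
\]
This is a vector space over $K(l)$, and it consists of the solutions on the generic line of direction $w$. We show that special lines rarely have more solutions. As usual, solutions of a first-order system that are linearly independent over the constants are linearly independent over the rational functions.

Let $\eta$ be a vector of rational functions on a non-vertical line $Z$. We say that $\eta$ has \emph{height at most $D$} if $\eta=U(x)/q(x)$, where $U\in K[x]^r$ and $0\ne q\in K[x]$ have degrees at most $D$. If $Z$ is not parallel to a singular line, then $S^\ga\eta=\eta(s+\ga)A_\ga(s)$ is a vector on $Z-\ga$. The map $S^\ga$ identifies the solutions on $Z$ with those on $Z-\ga$.

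\begin{lemma}\label{lem:height}
One can compute an integer $D$ with the following property. Let $w$ be a direction not excluded in Proposition~\ref{prop:growth}, and let $Z$ be a line $l=c$ of direction $w$ with $|\re c|\le1$. Let a singular direction $u$ and an integer $L\ge1$ satisfy
\begin{equation}\label{eq:long}
|l_j(w)|\ge L\quad\text{whenever } l_j(u)\ne0 .
\end{equation}
Then $S^{nu}\eta$ has height at most $D$ for every solution $\eta$ on $Z$ and all $0\le n\le L$.
\end{lemma}

The point is that $D$ depends on neither $w$ nor $L$.

\begin{proof}
By Proposition~\ref{prop:growth} it suffices to bound the number and the orders of the finite poles of the solution $\theta=S^{nu}\eta$ on $Z'=Z-nu$. Choose $s_*\in\Q^2$ with $l(s_*)=\re c$ and $\|s_*\|_\infty\le1$, and put $s_0=s_*-nu$. For a point $P\in Z'$, write $\re P=s_0+\tau(P)w$ with $\tau(P)\in\Q$. Then
\[
\re(l_j(P)-c_j)=(\tau(P)-\tau_j)\,l_j(w),\qquad
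\tau_j=\frac{\re c_j-l_j(s_*)+n\,l_j(u)}{l_j(w)} .
\]
By \eqref{eq:long}, $|\tau_j|\le|\re c_j|+\|l_j\|_1+|l_j(u)|$, which is a bound depending only on the system.

Let $P$ be a pole of $\theta$. For large $k$ the vector $\theta$ is regular at $P\pm kw$, and $\theta(s)=\theta(s\pm kw)A_{\pm kw}(s)$. By Lemma~\ref{lem:denom}, the order of the pole is at most $CJ$, and both $d_{kw}$ and $d_{-kw}$ vanish at $P$.

At most $J(2C+1)$ points of $Z'$ lie on a line $l_j=c_j+i$ with $|i|\le C$. If $P$ is not one of them, then $d_{kw}(P)=0$ means that $P$ lies on a line of some singular orbit $j$ with $\tau(P)<\tau_j$. Likewise, $P$ lies on a line of some orbit $j'$ with $\tau(P)>\tau_{j'}$. These two orbits are distinct and share a point, so they are not parallel. Their crossing points form $|\det(l_j,l_{j'})|$ classes modulo $\Z^2$. Each class meets $Z'$ in at most one class modulo $\Z w$, and $\tau(P+w)=\tau(P)+1$. Hence there are at most $|\det(l_j,l_{j'})|\,(1+|\tau_j-\tau_{j'}|)$ such poles for each pair $j,j'$.
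\end{proof}

\begin{lemma}\label{lem:chain}
Given $u\in\Z^2$ and $D$, one can compute $L$ with the following property. Let $\eta$ be any vector on a non-vertical line, rational or not, that is not parallel to a singular line. If $S^{nu}\eta$ has height at most $D$ for $0\le n\le L$, then it has height at most $D$ for all $n\ge0$.
\end{lemma}

\begin{proof}
Let $\cX$ be the quasi-affine variety of tuples $(t_0,c,U,q)$, where $t_0$ is not the slope of a singular line, $q\ne0$, and $U,q$ have degrees at most $D$. Such a tuple represents the vector $\eta=U/q$ on the line $y=t_0x+c$.

For fixed $n$ we have $S^{nu}\eta=\tilde U/\tilde q$, where the coefficients of $\tilde U$ and $\tilde q$ are polynomials on $\cX$ and $\tilde q$ is nowhere the zero polynomial. This vector has height at most $D$ exactly when the linear system $\tilde q\,U_1=q_1\tilde U$ has a non-zero solution $(U_1,q_1)$ of degrees at most $D$. That is a Zariski closed condition on $\cX$.

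Let $\cX_L\subset\cX$ be defined by these conditions for $0\le n\le L$. The closed sets $\cX_L$ decrease and can be compared effectively, so we can find $L$ with $\cX_L=\cX_{L+1}$. If $\eta$ is represented by a point of $\cX_L$, then that point lies in $\cX_{L+1}$, so $S^u\eta$ is again represented by a point of $\cX_L$. Induction completes the proof.
\end{proof}

\begin{prop}\label{prop:generic}
Outside a computable finite set of directions $w$, every solution on a line $Z$ of direction $w$ is the restriction of an element of $M^w\cap O_Z^r$.
\end{prop}

\begin{proof}
Take $D$ from Lemma~\ref{lem:height}, and take $L\geq1$ that serves in Lemma~\ref{lem:chain} for all singular directions $u$. Exclude the directions of Proposition~\ref{prop:growth}, and the finitely many $w$ for which two non-proportional forms $l_j$ both satisfy $|l_j(w)|<L$. For any other $w$, condition \eqref{eq:long} holds when $u$ is the direction of a singular orbit with minimal $|l_j(w)|$.

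Let $e$ be the dimension of the space of solutions on $Z\colon l=c$. We claim that $e\le\dim M^w$. After shifting $Z$ we may assume that $|\re c|\le1$. By the two lemmas, each of the distinct lines $Z-nu$, $n\ge0$, carries $e$ solutions of height at most $D$ that are linearly independent over $K(x)$. For the line $l=c'$, the existence of such solutions is a constructible condition on $c'$. It holds for infinitely many $c'$, hence for a transcendental one. So the equation $S^wm=m$ has $e$ independent solutions in $\overline{K(l)}\otimes_{K(l)}M$. This solution space equals $\overline{K(l)}\otimes_{K(l)}M^w$, which proves the claim.

Finally, $M^w\cap O_Z^r$ is a free module of rank $\dim M^w$ over the local ring of $K[l]$ at $l=c$. Its quotient by $l-c$ embeds in the space of solutions on $Z$. By the claim, the embedding is onto.
\end{proof}

It remains to treat one direction at a time. Here we have to control poles of higher order as well.

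\begin{prop}\label{prop:fixed}
For a given direction $w$ one can compute a non-zero polynomial $b\in K[l]$ such that every orbit of lines of direction $w$ contains a line $Z$ with the following property: if $m\in M$ and $(S^w-1)m\in O_Z^r$, then $m\in M^w+b^{-1}O_Z^r$.
\end{prop}

\begin{proof}
After a unimodular change of variables, $w=e_2$ and $l=x$. Define $S_2^*\xi=A_2^{-1}\si_2(\xi)$ on columns, so that $\si_2(m\xi)=(S_2m)(S_2^*\xi)$. Take a cyclic vector $\xi_0$ for $S_2^*$, put $\xi_j=(S_2^*)^j\xi_0$ and $\Xi=(\xi_0,\dots,\xi_{r-1})$, and take a non-trivial relation $\sum_{j\le r}p_j\xi_j=0$ with $p_j\in K[x,y]$. The map $m\mapsto\mu=m\xi_0$ identifies the system $S_2m=m$ with the scalar equation $\mathcal L\mu=0$, where $\mathcal L=\sum_jp_j\si_2^j$. Write
\[
\mathcal L(y^\alpha)=I(x,\alpha)\,y^{\alpha+\delta}+\text{lower powers of }y,\qquad 0\ne I\in K[x,\alpha].
\]

We first show that the roots $\alpha\in\overline{K(x)}$ of $I$ lie in $\Q x+K$. Modulo $\Z$, these roots are exactly the exponents of the non-zero formal solutions of $S_2m=m$ with entries in $y^\alpha\,\overline{K(x)}((1/y))$. Extend $\si_1$ to $\overline{K(x)}$. The operator $S_1$ takes a solution with exponent $\alpha$ to one with exponent $\si_1\alpha$. There are finitely many exponents modulo $\Z$, so $\si_1^k\alpha-\alpha=n\in\Z$ for some $k\ge1$. Then $\alpha-nx/k$ is fixed by $\si_1^k$. Its minimal polynomial over $K(x)$ has periodic, hence constant, coefficients, so $\alpha-nx/k\in K$.

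Consider the leading coefficient of $I$ in $\alpha$, and the leading coefficients in $y$ of $d_{e_2}$ and of the denominators of $\Xi^{-1},\xi_0,\dots,\xi_r$. Choose $n_0$ larger than $\re$ of all their roots. Every orbit of vertical lines contains a line $Z\colon x=c$ with $n_0\le\re c<n_0+1$. All bounds below are computable and are the same for all these $c$.

Suppose that $S_2m\equiv m\pmod{O_Z^r}$. The class of $m$ modulo $O_Z^r$ is given by its polar part $\sum_{i\geq1} m_i(y)(x-c)^{-i}$, with $m_i\in K(y)^r$. We bound the degrees and the poles of the $m_i$.

\emph{Degrees.} Modulo $O_Z$ we have $m\xi_j\equiv\si_2^j\mu$, and therefore $\mathcal L\mu\equiv0$. If the polar part of $\mu$ is non-zero, let $k$ be the largest degree in $y$ of its coefficients. The coefficient of $y^{k+\delta}$ in $\mathcal L\mu$ gives $I(c,k)=0$. Thus $k=\re k$ is the real part of the value at $c$ of one of finitely many elements of $\Q x+K$, and so it is bounded above. Multiplying by $\Xi^{-1}$, we obtain a bound for the degrees of the $m_i$.

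\emph{Poles.} Let $y_0$ be a pole of some $m_i$. For large $k$ we have $m\equiv\si_2^{\pm k}(m)A_{\pm ke_2}$, and the polar parts of $\si_2^{\pm k}(m)$ are regular at $y_0$. Hence the polar parts of $d_{\pm ke_2}m$ are regular at $y_0$, and both $d_{ke_2}$ and $d_{-ke_2}$ vanish at $(c,y_0)$. Their vertical factors do not vanish there. By the definition of $d_\ga$, the first vanishing bounds $\re y_0$ from above and the second from below. So every line $l_j=c_j+n$ through $(c,y_0)$ has $|n|\le n_1$ for a fixed $n_1$. Let $q$ be the product of $(l_j-c_j-n)^C$ over the non-vertical singular orbits and $|n|\le n_1$. Then the polar part of $qm$ is polynomial in $y$.

Consequently $m\equiv U/q\pmod{O_Z^r}$, where $U\in K(x)[y]^r$ has degree in $y$ at most a fixed $D_1$. On such $U$, the $K(x)$-linear map
\[
U\longmapsto q\,\si_2(q)\,d_{e_2}\,(S_2-1)(U/q)
\]
is given, in the monomial bases, by a matrix over $K[x]$ that does not depend on $c$. Let $b$ be its last non-zero invariant factor, or $b=1$ if the matrix is zero. The image of our $U$ is regular at $x=c$. By the Smith normal form, $U$ is the sum of an element of the kernel and a vector $U_1$ with $bU_1$ regular at $x=c$. Dividing by $q$, which is a unit of $O_Z$, gives the result.
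\end{proof}

\begin{thm}\label{thm:lines}
One can compute a finite union $\cE$ of orbits of rational lines, containing the singular orbits, and an integer $k\ge0$ with the following property. Let $Z\colon l=c$ be a rational line of direction $w$, and let $m\in M$ satisfy $(S^w-1)m\in O_Z^r$. Then
\[
m\in M^w+O_Z^r\quad\text{if } Z\notin\cE,\qquad
m\in M^w+(l-c)^{-k}O_Z^r\quad\text{if } Z\in\cE .
\]
\end{thm}

\begin{proof}
Suppose that $w$ is covered by Proposition~\ref{prop:generic} and that $m$ has a pole of order $n\ge1$ along $Z$. Then $(l-c)^nm$ restricts to a solution on $Z$, which is the restriction of some $m_0\in M^w\cap O_Z^r$. Subtracting $(l-c)^{-n}m_0\in M^w$ lowers the order of the pole, and induction gives $m\in M^w+O_Z^r$.

For each of the finitely many other directions, apply Proposition~\ref{prop:fixed}. Let $\cE$ consist of the singular orbits and the orbits of the zero lines of the polynomials $b$. The operators $S^\ga$ commute with $S^w$ and preserve $M^w$. They preserve the orders of poles along non-singular orbits, and by Lemma~\ref{lem:denom} they change them by at most $C$ along singular ones. So the statement passes from one line of an orbit to all the others, with $k=2C+\max\deg b$.
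\end{proof}

\begin{cor}\label{cor:lines}
Let $Z\notin\cE$ be a rational line of direction $w$. Every rational solution of $\eta(s+w)A_w(s)=\eta(s)$ on $Z$ is the restriction of a rational solution of the same equation in the plane.
\end{cor}

\begin{proof}
Lift $\eta$ to $\tilde\eta\in O_Z^r$ and apply Theorem~\ref{thm:lines} to $m=\tilde\eta/(l-c)$.
\end{proof}

\section{The summation algorithm for double sums}\label{sec:algorithm}

Put $\bar M=M/(S_2-1)M$. This is an infinite-dimensional vector space over $K(x)$, on which $S_1$ acts bijectively and semilinearly. A vector $f$ is summable if and only if its class satisfies $\bar f=(S_1-1)\bar g$ for some $\bar g\in\bar M$. By \eqref{eq:single}, we can compute the linear relations among any finitely many classes in $\bar M$. The missing piece is a finite-dimensional space in which to look for $\bar g$.

\begin{lemma}\label{lem:space}
Given $f_1,\dots,f_N\in M$, one can compute a finite spanning set of a subspace $\cU\subset\bar M$ with the following property. If a $K$-linear combination $f$ of the $f_i$ is summable, then $\bar f=(S_1-1)\bar g$ for some $\bar g\in\cU$.
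\end{lemma}

\begin{proof}
In this proof all curves are non-vertical, so they are the primes of $K(x)[y]$. Sort the poles of the $f_i$ into orbits (see \cite{HW} for the test of shift equivalence). Add to $\cE$ the orbits of those that are rational lines. Let $a$ bound the orders of all the poles. For $Z\colon l=c$ in $\cE$ put
\[
L_Z=(l-c)^{-a}\sum_{\ga\in\Z^2}S^\ga O^r_{Z+\ga},\qquad L_Z^+=(l-c)^{-a-C-k}L_Z,
\]
and for every other curve put $L_Z=L_Z^+=O_Z^r$. Both families contain $O_Z^r$ and are equivariant, that is, $S^\ga L_{Z+\ga}=L_Z$ and likewise for $L_Z^+$. All $f_i$ lie in $L_Z$ for every rational line $Z$. For $Z\in\cE$, Lemma~\ref{lem:denom} gives $L_Z\subset(l-c)^{-a-C}O_Z^r$. So Theorem~\ref{thm:lines} shows that, for every rational line,
\begin{equation}\label{eq:lift}
(S^w-1)m\in L_Z\quad\Longrightarrow\quad m\in M^w+L_Z^+ .
\end{equation}

By partial fractions, the equivariant map $M\to\bigoplus_ZM/L_Z$ is onto, and the same holds for $L_Z^+$. Modulo the image of $S_2-1$, the target becomes the direct sum of the $M/L_Z$ over representatives of the curves modulo $\Z e_2$. We call the image of $\bar g$ in this quotient its \emph{polar part}. Suppose that $\bar f=(S_1-1)\bar g$, and consider the polar part of $\bar g$ one orbit at a time.

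\emph{Orbits with trivial stabiliser.} The representatives are $Z+je_1$, $j\in\Z$. The operator $S_1$ maps the summand $j+1$ isomorphically to the summand $j$ and preserves the orders of poles. The polar part of $\bar g$ has finite support, so it is obtained from that of $\bar f$ by taking partial sums. Its support therefore lies in the convex hull of the supports for the $\bar f_i$, and its orders are at most $a$. Hence, on all these orbits together, $\bar g$ has the polar part of a vector $U/q_1$, where $q_1$ is a fixed computable polynomial and $\deg_yU<\deg_yq_1$.

\emph{Orbits of rational lines.} Let $Z\colon l=c$ have direction $w$ with $w_1>0$. The representatives are $Z-je_1$, $0\le j<w_1$. Here $\bar f$ has no polar part, so that of $\bar g$ is fixed by $S_1$. It is therefore of the form $(m,S_1m,\dots,S_1^{w_1-1}m)$ with $(S^w-1)m\in L_Z$. By \eqref{eq:lift}, $m\equiv m_0\pmod{L_Z^+}$ for some $m_0\in M^w$.

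For a curve $Z'$ that is not a line parallel to $Z$, we have $m_0\in L_{Z'+nw}$ for large $n$, and so $m_0\in L_{Z'}$. We may also assume that $m_0\in L_{Z'}$ for the parallel lines $Z'\ne Z$. To achieve this, multiply $m_0$ by a polynomial in $l$ that equals $1$ to high order at $c$ and vanishes to high order on the other parallel poles. Now $g_0=\sum_{j=0}^{w_1-1}S_1^jm_0$ satisfies
\[
(S_1-1)g_0=(S_1^{w_1}-1)m_0=(S_2^{-w_2}-1)m_0\in(S_2-1)M .
\]
We can thus replace $g$ by $g-g_0$. This removes the polar part on the orbit of $Z$, taken with respect to the lattices $L^+$, and changes nothing on the other orbits.

After finitely many such replacements, $\bar g$ is the class of $U/q_1+g_1$ with $g_1\in\cM=\bigcap_ZL_Z^+$. It remains to find a finite-dimensional space that contains the image of $\cM$ in $\bar M$.

The elements of $\cM$ have poles of bounded order, and only on lines of $\cE$. In each orbit $\{l=c+n\}$ of $\cE$ fix a window $|n|\le n_0$ that contains the poles of $A_{\pm e_2}$, with $n_0\ge|l(e_2)|$. If $g_1$ has a pole outside the window, the corresponding partial fraction lies in $\cM$. Applying $S_2$ or $S_2^{-1}$ to this fraction does not change its class in $\bar M$, moves the pole towards the window, and creates other poles only inside the windows. Hence the image of $\cM$ lies in the image of $q_2^{-1}K(x)[y]^r$ for a computable polynomial $q_2$.

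Finally, let $m$ be $q_2^{-1}$ times a standard basis vector, and take a non-trivial relation $\sum_jp_jS_2^jm=0$ with $p_j\in K(x)[y]$. Multiplying it by $y^n$ shows that
\[
\Big(\sum_j\si_2^{-j}(y^np_j)\Big)m\in(S_2-1)M .
\]
The polynomial in parentheses has degree at most $n+\delta$ for a fixed $\delta$, and its coefficient of $y^{n+\delta}$ is a non-zero polynomial in $n$. So it has degree exactly $n+\delta$ for all $n$ beyond a computable bound. Therefore finitely many of the $y^nm$ span the image of $K(x)[y]\,m$. These vectors, together with the $U/q_1$, span the required space $\cU$.
\end{proof}

\begin{thm}\label{thm:main}
There is an algorithm which, given $A_1,A_2\in\GL_r(K(x,y))$ satisfying \eqref{eq:compat} and vectors $f_1,\dots,f_N\in K(x,y)^r$, computes a basis of the space of all $(c_1,\dots,c_N)\in K^N$ for which the equation
\[
\sum_{i=1}^Nc_if_i=g(x+1,y)A_1-g+h(x,y+1)A_2-h
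\]
has a solution $g,h\in K(x,y)^r$. It also computes such $g$ and $h$ for each basis vector. In particular, summability is decidable.
\end{thm}

For $r=N=1$ this is Gosper's decision problem in two variables. There it is no restriction to ask for rational multiples of the summand, since dissimilar hypergeometric terms are linearly independent over the rational functions.

For creative telescoping, let the term $H$ depend on a third discrete variable $n$, with shift matrices over $K_0(n,x,y)$ for a finitely generated field $K_0$. Let $S_n$ be the corresponding operator, and let $f$ be a matrix over $K_0(n,x,y)$ with $r$ columns. A \emph{telescoper} for $f$ is a non-zero operator $\sum_{j\le d}C_j(n)S_n^j$ such that every row of $\sum_jC_j(n)S_n^jf$ is summable in $x$ and $y$. The coefficients $C_j$ may be scalars or matrices over $K_0(n)$.

\begin{cor}\label{cor:tel}
For every $d$ one can compute all telescopers of order at most $d$ for $f$, with scalar or with matrix coefficients, together with their certificates. If $f$ has a telescoper, one can compute a telescoper of minimal order.
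\end{cor}

\begin{proof}
With matrix coefficients, apply Theorem~\ref{thm:main} over $K=\overline{K_0(n)}$ to the rows of $f,S_nf,\dots,S_n^df$. With scalar coefficients, first regard $f$ as a single vector for a direct sum of copies of the system. The problem is linear and defined over $K_0(n)$, so expansion in a basis of a finite extension gives solutions over $K_0(n)$. For the last claim, increase $d$ until a telescoper appears.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Normalise the system by Lemma~\ref{lem:normal}, and compute $\cU$ from Lemma~\ref{lem:space}. On $\bar M\oplus K(x)^N$ define the bijective semilinear map
\[
\tilde S(\bar g,c)=\Big(S_1\bar g-\sum_i\si_1(c_i)\bar f_i,\ \si_1c\Big).
\]
Its fixed vectors are the pairs with $c\in K^N$ and $(S_1-1)\bar g=\sum_ic_i\bar f_i$. By Lemma~\ref{lem:space}, every $c$ that we seek occurs in a fixed vector of $\cU_0=\cU\oplus K(x)^N$.

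Put $\cU_{j+1}=\cU_j\cap\tilde S\cU_j$. These spaces are finite-dimensional, they contain the fixed vectors of $\cU_0$, and they can be computed by \eqref{eq:single}. The chain stops at a space that $\tilde S$ maps onto itself. In a basis of this space, the fixed vectors are the rational solutions of an invertible first-order system in the single variable $x$, and \cite{AB} computes them. This yields $c$ and $g$. One more application of \eqref{eq:single} yields $h$.
\end{proof}

\section{Further sums and discussion}\label{sec:discussion}

Theorem~\ref{thm:main} is a decision procedure, and we make no claim about its efficiency. Several of its steps proceed by enumeration, and we have no bound for the length of the chain in Lemma~\ref{lem:chain}. An explicit bound would make the list $\cE$ explicit as well, and would turn the method into an ansatz with a guaranteed denominator. As always in creative telescoping, the passage from a certificate to a recurrence for a definite sum needs separate attention to boundary terms and poles.

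Corollary~\ref{cor:lines} can be read without reference to summation. Twist a two-parameter contiguous family by any fixed hypergeometric term. Then, outside finitely many orbits of lines, a closed-form solution of that shape along a line is never isolated: it belongs to a family on the parallel lines. The corollary applies equally to the two-dimensional conservative matrix fields used in irrationality problems \cite{LBK}, which are solutions of \eqref{eq:compat} up to transposition.

Two questions are not settled here. Corollary~\ref{cor:tel} treats each order separately, so it does not decide whether a summand that is not holonomic has a telescoper of some order; for single sums this is done in \cite{Du}. The second question concerns three or more summation variables. There the residue of a certificate along a hyperplane is a closed difference form, and no longer a single rational vector. The heights used in Section~\ref{sec:lines} then cease to live on a finite-dimensional variety. We expect an analogue of Theorem~\ref{thm:lines} to hold, but our argument does not prove it.

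\end{document}
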